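\documentclass[reqno, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm, fullpage}

\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Thick subcategories over noetherian ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $R$ is an $\E_\infty$-ring with noetherian homotopy, then the thick subcategories of perfect $R$-modules are classified by the specialization closed sets of homogeneous primes of $\pi_*R$. In other words, each is generated by quotients $R/(a_1,\dots,a_r)$. Earlier theorems of this kind assume that $R$ is discrete, regular or rational, or that it arises from a group or a suitable space.
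\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be an $\E_\infty$-ring, let $J=(a_1,\dots,a_r)$ be a sequence in $\pi_*R$, and put $R/J=\bigotimes_R R/a_j$. When $R$ is even, Hahn and Wilson \cite{HW} showed that $R/J$ is an $\E_1$-$R$-algebra whether or not $J$ is regular, extending work of Angeltveit \cite{Ang}. If $J$ is regular and generates a prime, then a localization of $R/J$ is a field. Such fields can be used to classify thick subcategories, in the manner of the Morava $K$-theories.

A general quotient is not a field, and one can ask whether it does the same job. When $\pi_*R$ is noetherian, the question is whether every thick subcategory of $\Perf(R)$ is generated by the quotients $R/J$ that it contains. This is known in several cases:

\begin{itemize}
\item Hopkins \cite{Hop} and Neeman \cite{Nee} proved it for discrete rings.
\item Benson, Carlson and Rickard \cite{BCR} proved it for the cochains on a finite $p$-group, and Benson and Greenlees \cite{BG} for compact Lie groups. Barthel, Castellana, Heard and Valenzuela \cite{BCHV} treat many more spaces with noetherian mod $p$ cohomology, and reduce the rest to an analogue of Chouinard's theorem.
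\item Mathew \cite{Mat15} and Dell'Ambrogio and Stanley \cite{DS} proved it for even rings with regular homotopy, using the fields above. The Lubin--Tate cochains on a finite group are treated in \cite{BCHNP}.
\item Mathew \cite{Mat17} proved it for all rational $R$, by constructing residue fields. This is the result closest to ours.
\end{itemize}

To our knowledge the general case has been open even for even rings, for $K(n)$-local rings and for $\F_p$-algebras. We settle it. For a perfect module $M$, let $\supp M$ be the set of homogeneous primes $\fp$ with $\pi_*M_\fp\neq0$.

\begin{thm}\label{thm:main}
Let $R$ be an $\E_\infty$-ring such that $\pi_*R$ is noetherian. Then $\mathcal{T}\mapsto\bigcup_{M\in\mathcal{T}}\supp M$ is a bijection from the thick subcategories of $\Perf(R)$ to the specialization closed subsets of $\Spec^h\pi_*R$.
\end{thm}

Equivalently, Balmer's comparison map \cite{Bal10} from the spectrum of $\Perf(R)$ to $\Spec^h\pi_*R$ is a homeomorphism. We deduce this from a stronger statement about algebras. Say that an $\E_1$-$R$-algebra $A$ \emph{lies over} $\fp$ if $A\neq0$, the homogeneous elements of $\fp$ are nilpotent in $\pi_*A$, and all other homogeneous elements of $\pi_*R$ are units in $\pi_*A$.

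\begin{thm}\label{thm:alg}
Let $R$ be as in Theorem \ref{thm:main}. If $A$ and $B$ are $\E_1$-$R$-algebras lying over the same prime, then $A\otimes_RB\neq0$.
\end{thm}

\begin{rmk}
If $R$ is even and $J$ generates $\fp$, then the Hahn--Wilson algebra $R_\fp/J$ lies over $\fp$. By Theorem \ref{thm:alg}, these algebras share a basic property of the Morava $K$-theories. A tensor product $A\otimes_RB$ of algebras is nonzero exactly when some $R_\fp/J$ annihilates neither $A$ nor $B$.
\end{rmk}

\begin{rmk}
Theorem \ref{thm:main} applies to $C^*(X;\F_p)$ for every space $X$ with noetherian mod $p$ cohomology. It also applies to the thick subcategory generated by the unit in any idempotent complete stably symmetric monoidal $\infty$-category whose unit has noetherian graded endomorphism ring. We do not classify localizing subcategories, and our proof does not cover $\E_2$-rings.
\end{rmk}

\begin{rmk}
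Residue fields need not exist in this generality, as $\F_p^{tC_p}$ shows for $p$ odd (compare \cite{BKS}). Instead we show that, over a single prime, $R$ has no nonconstant ``functions'' (Section \ref{sec:functions}). We then show that two algebras with zero tensor product would be separated by one. At finite height this uses the chromatic Nullstellensatz \cite{BSY} (Section \ref{sec:fields}). At infinite height it uses a cell decomposition of $R$ and the homology of free $\E_\infty$-rings (Sections \ref{sec:amalg}--\ref{sec:cells}).
\end{rmk}

Throughout, elements, ideals and polynomials are homogeneous. Algebras are $\E_1$-algebras unless we say otherwise, and undecorated tensor products are taken over the evident base.

\section{Reduction}

We use a version of Balmer's homological spectrum \cite{Bal20}, in the style of the constructible spectrum of \cite{BSY}. A description of this kind is also given by Barthel, Hyslop and Ramzi \cite{BHR}.

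Let $T$ be an $\E_\infty$-ring. A filtered colimit of $T$-algebras vanishes only if one of its terms does, and $A\otimes B$ is a retract of $A\otimes A\otimes B$ as a module. A \emph{point} of $T$ is a set $x$ of equivalence classes of compact $T$-algebras which is maximal subject to
\[
B_x:=\bigotimes_{B\in x}B\neq0.
\]
Let $|T|$ be the set of points. For an algebra $A$ put $V(A)=\{x: A\otimes B_x\neq0\}$, and call such sets \emph{closed}. For a perfect module $M$ put $V(M)=V(\End M)$. This is the set of $x$ with $M\otimes B_x\ne0$.

\begin{lem}\label{lem:points}
\begin{enumerate}
\item[(a)] $V(\bigotimes_iA_i)=\bigcap_iV(A_i)$ and $V(B_x)=\{x\}$, and $V(A)$ is empty only if $A=0$. So a family of closed sets with nonempty finite intersections has a common point (``compactness'').
\item[(b)] A map $T\to T'$ induces $|T'|\to|T|$. The preimage of $V(A)$ is $V(T'\otimes_TA)$. The image of $V(A')$ is the closed set of the underlying $T$-algebra of $A'$.
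\item[(c)] If $x_1\in|T_1|$ and $x_2\in|T_2|$ lie over the same point of $T$, then some point of $T_1\otimes_TT_2$ lies over both.
\item[(d)] Let $T$ be a filtered colimit of rings $T_\alpha$. A point of $T$ is determined by its images in the $|T_\alpha|$. If nonempty closed sets $Z_\alpha\subseteq|T_\alpha|$ are carried into one another by the transition maps, then some point of $T$ lies over all of them.
\item[(e)] Each $c\in\pi_*T$ is either nilpotent or a unit in $\pi_*B_x$. In the first case we say that $c$ \emph{vanishes at} $x$, and these $c$ generate a prime $\fp_x$. The vanishing locus of $c$ and its complement are both closed. Also, $c$ vanishes on $V(A)$ if and only if it is nilpotent in $\pi_*A$.
\item[(f)] If $M$ and $M'$ are perfect and $V(M')\subseteq V(M)$, then $M'$ is in the thick subcategory generated by $M$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $A$ as a filtered colimit of compact algebras $A_\alpha$. By maximality, $x\in V(A)$ if and only if $x$ contains every $A_\alpha$. If $A\neq0$, Zorn's lemma gives such an $x$. This proves (a).

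Let $x'\in|T'|$. By (a), the compact $T$-algebras $A$ with $A\otimes_TB_{x'}\neq0$ have nonzero tensor product. They include the members of any point in the closed set of the $T$-algebra $B_{x'}$. So that closed set is a single point, which we take as the image of $x'$. Now (b) follows from (a), and (c) holds because $B_{x_1}\otimes_TB_{x_2}\neq0$.

For (d), if $x\neq x'$ then $B_x\otimes_TB_{x'}=0$, so $B_x\otimes_{T_\alpha}B_{x'}=0$ for some $\alpha$. Similarly, a finite intersection of preimages of the $Z_\alpha$ that is empty in $|T|$ is already empty in some $|T_\beta|$. It contains $Z_\beta$, so this cannot happen, and compactness applies.

For (e), the algebras $T[1/c]$ and $\End(T/c)$ have zero tensor product, and no nonzero algebra is annihilated by both. So their closed sets are complementary.

For (f), let $T'$ be the finite localization of $T$ away from $M$. Then $V(T')$ misses $V(M)$, so $T'\otimes M'=0$. Thus the compact object $M'$ is in the localizing subcategory generated by $M$, and hence in the thick one.
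\end{proof}

The algebra $B_x$ lies over $\fp_x$. If $A$ lies over $\fp$, then $V(A)$ is a nonempty set of points with $\fp_x=\fp$. So Theorem \ref{thm:alg} says exactly that $x\mapsto\fp_x$ is injective on $|R|$.

\begin{proof}[Proof of Theorem \ref{thm:main}, given Theorem \ref{thm:alg}]
Let $M$ be perfect and let $J$ generate $\fp$. By Nakayama's lemma, $\fp\in\supp M$ if and only if $M_\fp\otimes R/J\neq0$. This holds if and only if $V(M)$ contains a point over $\fp$. By injectivity, $V(M)$ is then the full preimage of $\supp M$. So if $\supp M'\subseteq\supp M$, Lemma \ref{lem:points}(f) shows that $M$ generates $M'$. The sets $\supp M$ are exactly the closed subsets of the noetherian space $\Spec^h\pi_*R$, since each closed subset is the support of some $R/J$. The theorem follows.
\end{proof}

To prove Theorem \ref{thm:alg} we may localize. From now on $\pi_*R$ is noetherian with a unique maximal homogeneous ideal $\fm$, and $L=\pi_*R/\fm$ has characteristic $p\geq0$. Let $Y=R/J$, where $J$ is a finite sequence of even elements with radical $\fm$. Put
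\[
X=V(Y)=\{x\in|R|:\fp_x=\fm\}.
\]
\emph{We must show that $X$ is a single point.} By Lemma \ref{lem:points}(f), a perfect module $M$ with $V(M)\subseteq X$ has homotopy of finite length. The next lemma is standard.

\begin{lem}\label{lem:conn}
If $X=V(M_0)\sqcup V(M_1)$ with $M_0$ and $M_1$ perfect, then $M_0=0$ or $M_1=0$.
\end{lem}

\begin{proof}
The modules $Y$ and $M_0\oplus M_1$ generate the same thick subcategory, and there are no nonzero maps between shifts of $M_0$ and $M_1$. So the $Y$-cellular approximation of $R$ is the sum of the $M_0$- and $M_1$-cellular approximations. Its endomorphism ring is the completion of $R$ at $\fm$, whose homotopy is $(\pi_*R)^\wedge_\fm$ \cite{GM}. This has no nontrivial idempotents.
\end{proof}

\begin{lem}\label{lem:height}
If $p>0$, there is an $n$ with $1\leq n\leq\infty$ such that $K(n)\otimes B_x\neq0$ for all $x\in X$. Here $K(\infty)=\F_p$.
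\end{lem}

\begin{proof}
By the nilpotence theorem \cite{DHS,HS}, each $x\in X$ has $K(n)\otimes B_x\neq0$ for some $n\geq1$. This $n$ is unique by Lemma \ref{lem:points}(a), and we call it the height of $x$. Suppose that the least height $n$ occurring in $X$ is finite. Let $Z$ be a finite complex of type $n$ with a $v_n$-self map $v$ \cite{HS}. Then $V(Z\otimes Y)=X$. Since $\pi_*\End_R(Z\otimes Y)$ has finite length, $Z\otimes Y$ splits as $M_0\oplus M_1$, with $v$ invertible on $M_0$ and nilpotent on $M_1$. The points of height $n$ form $V(M_0)$ and the others form $V(M_1)$. Now apply Lemma \ref{lem:conn}.
\end{proof}

We call $n$ the \emph{height} of $X$, and put $n=0$ if $p=0$.

\section{Functions}\label{sec:functions}

Let $\Lambda=\Z_{(p)}$, or $\Q$ if $p=0$. For a finitely generated projective right $\Lambda[\Sigma_k]$-module $P$, write $P(Z)=P\otimes_{\Sigma_k}Z^{\otimes k}$. This is a retract of a finite sum of copies of $Z^{\otimes k}$. The following is a form of Jeff Smith's idempotent method \cite[Appendix C]{Rav}.

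\begin{lem}\label{lem:smith}
Let $N$ be a perfect module over an $\E_\infty$-ring $T$ with $\pi_0T$ a $\Lambda$-algebra. For some $k$ there is a nonzero idempotent $\varepsilon\in\Lambda[\Sigma_k]$ which acts as zero on $N^{\otimes k}$.
\end{lem}

\begin{proof}
We may assume that $N$ is a finite cell module, with $c$ cells. If $p=0$, let $p$ stand for any prime in this proof. Consider the partition $((p-1)a,\dots,2(p-1),p-1)$ of $k=(p-1)a(a+1)/2$. Its hook lengths have the form $pi+j$ with $0\leq i<a$ and $0<j<p$. So the central idempotent $\varepsilon$ of the corresponding character $\chi$ is $p$-integral, and $\chi(1)\geq k!/(pa)^k>c^k$ for large $a$. The cells give a finite equivariant filtration of $N^{\otimes k}$. Its associated graded is free on $c^k$ generators, which are permuted up to sign. So $\varepsilon$ annihilates the associated graded, and hence $N^{\otimes k}$.
\end{proof}

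We will use the following observation. Let $Z'\to Z\to Z''$ be a cofiber sequence, and let $B$ be an algebra such that $Z'\otimes B\to Z\otimes B$ is a split monomorphism of $B$-modules. Let $U$ be a $B$-module, and put $h(-)=\pi_*(-\otimes U)$. Filter $Z^{\otimes k}$ by the number of factors lying in $Z'$. After tensoring with $U$ this filtration splits nonequivariantly, as one sees by applying the splitting to one factor at a time. Hence:

\begin{itemize}
\item[$(*)$] The $\Sigma_k$-module $h(Z^{\otimes k})$ has a filtration whose quotients are induced from the modules $h(Z'^{\otimes i}\otimes Z''^{\otimes(k-i)})$. The submodule at one end is $h(Z'^{\otimes k})$. The quotient at the other end is $h(Z''^{\otimes k})$, and its kernel is spanned by the images of the $k$ maps which place $Z'$ in one factor.
\end{itemize}

Let $N$ be a perfect $R$-module and let $e\in\pi_0N$. Call $(N,e)$ \emph{uniform} if, for all $a\geq1$ and all $P$, the set $V(P(N^{\otimes a}/e^{\otimes a}))$ either contains $X$ or misses $X$.

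\begin{prop}\label{prop:const}
Let $(N,e)$ be uniform and let $y\in\pi_dN$. Suppose given a family of triples $(T,B,f)$, where $T$ is an $\E_\infty$-$R$-algebra, $B$ is a $T$-algebra and $f\in\pi_dT$. Assume that:
\begin{itemize}
\item $e\colon B\to N\otimes_RB$ is a split monomorphism of $B$-modules;
\item $y=f\cdot e$ in $\pi_*(N\otimes_RB)$;
\item the union of the images of the sets $V(B)$ in $|R|$ is $X$.
\end{itemize}
Then either each $f$ vanishes on all of $V(B)$, or no $f$ vanishes at any point of $V(B)$.
\end{prop}

The idea is that the graph of $1/f$ is the support of a perfect module over $R[s]$, and it misses $s=0$. Nakayama's lemma then forces $f$ to be algebraic over $L$.

\begin{proof}
If $p\neq2$, odd classes vanish at every point, so we may assume that $d$ is even or $p=2$. If $p>0$ and $L$ is not concentrated in degree $0$, we arrange that $d=0$. To do so, replace $(N,e,y,f)$ by $(N^{\otimes a},e^{\otimes a},uy^{\otimes a},uf^a)$ for a suitable $a\ge1$ and a unit $u\in\pi_*R$.

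\emph{Step 1: detecting the vanishing of a section.} Let $Q$ be the cofiber of $e\otimes e$. By Lemma \ref{lem:smith} there is a least $k\geq1$ such that $V(P(Q))$ misses $X$ for some $P\neq0$. Fix such a $P$, and put $Z=P\otimes_{\Sigma_{k-1}}Q^{\otimes(k-1)}$. By minimality and uniformity, $X\subseteq V(Z)$. So $Z$ annihilates no nonzero $\fm$-torsion module, whereas $P(Q)$ annihilates all of them.

For an $\E_\infty$-$R$-algebra $R'$ and $\sigma\in\pi_*(N\otimes_RR')$, let $C$ be the cofiber of $\sigma\otimes\sigma$, formed in $R'$-modules. Define a perfect $R'$-module by $M(\sigma)=P(C)$. Let $T'=R'\otimes_RT$, let $B'$ be a $T'$-algebra under $B$, and suppose that $\sigma=c\cdot e$ in $\pi_*(N\otimes_RB')$ with $c\in\pi_*T'$. We claim that, for any $B'$-module $U$:
\begin{enumerate}
\item[(i)] if $c$ is a unit in $\pi_*B'$, then $M(\sigma)\otimes_{R'}U=0$;
\item[(ii)] if $c^2=0$ in $\pi_*B'$ and $U\neq0$, then $M(\sigma)\otimes_{R'}U\neq0$.
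\end{enumerate}
Note that $U$ is $\fm$-torsion. Put $h(-)=\pi_*(-\otimes_{R'}U)$ and $\tilde N=N\otimes N$, and suppress base change to $R'$.

In case (i), $(*)$ identifies $h(C^{\otimes k})$ and $h(Q^{\otimes k})$ with the same quotient of $h(\tilde N^{\otimes k})$. So $h(P(C))=h(P(Q))=0$. In case (ii), $\sigma\otimes\sigma$ is null over $B'$, so $h(\tilde N^{\otimes k})$ embeds in $h(C^{\otimes k})$. By $(*)$ it has a subquotient induced from $h(Q^{\otimes(k-1)})$. Applying the exact functor $P\otimes_{\Sigma_k}-$ to this subquotient gives $h(Z)\neq0$. This proves the claim.

For $w\in V(B)$ we now write $B_w$ for $B\otimes_TB_w$. Recall that $c^2$ is zero in $\pi_*\End(T'/c)$. The claim shows that $M_0=M(y)\otimes Y$ satisfies
\[
M_0\otimes_RB_w\neq0\iff f\text{ vanishes at }w.
\]
Next let $R'=R_1[s]$ be a polynomial $\E_\infty$-algebra over an $\E_\infty$-$R$-algebra $R_1$, with $|s|=-d$. Put $\mathcal{M}=M(e-sy)$, so that $c=1-sf$. Then $\mathcal{M}/s=R_1\otimes_RP(Q)$. Moreover:
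\begin{enumerate}
\item[(iii)] if $f$ vanishes at $w$, then $\mathcal{M}\otimes_RB_w=0$;
\item[(iv)] if $f$ does not vanish at $w$, and $U_0$ is an $R_1$-module with $U_0\otimes_RB_w\neq0$, then $\mathcal{M}\otimes_{R'}U_0[s]\otimes_RB_w\neq0$.
\end{enumerate}
Here (iii) follows from (i). For (iv), apply (ii) to the cofiber of $1-sf$ on $U_0[s]\otimes_RB_w$. This cofiber is equivalent to $U_0\otimes_RB_w$, and it is a module over $(R'\otimes_RB_w)\otimes_{T'}\End(T'/(1-sf))$.

\emph{Step 2: the case $d=0$ or $p=0$.} Here we may take $R_1=R$. The $(\pi_*R)[s]$-module $\pi_*(\mathcal{M}\otimes Y)$ is finitely generated. The ideal $\fm$ acts nilpotently on it, and $s$ acts invertibly. So some $g\in1+s(\pi_*R)[s]$ of degree $0$ acts nilpotently on it. After discarding its coefficients in $\fm$, we may assume that the leading coefficient of $g$ is a unit. Then $M_1=(\mathcal{M}\otimes Y)/g$ is perfect over $R$. By (iii) and (iv), with $U_0=Y$, we have $M_1\otimes_RB_w\neq0$ exactly when $f$ does not vanish at $w$. So $X=V(M_0)\sqcup V(M_1)$, and Lemma \ref{lem:conn} finishes this case.

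\emph{Step 3: the remaining case.} Now $p>0$, $d\neq0$, and $L$ is concentrated in degree $0$. We show that $f$ vanishes at every $w$. Suppose it does not vanish at some $w$. Take $R_1=R\otimes\F_p$ and $R'=R\otimes\F_p[s]$.

The spectra $Y$ and $\End_R(Y)$ are bounded, with homotopy killed by a power of $p$. So they are finite extensions of $\F_p$-modules. Let $I$ be the fiber of the unit map from the sphere to $\F_p$. It follows that $I^{\otimes m}\to\End_R(Y)$ is null for large $m$. Hence, as an $R$-module, $Y$ is a retract of a finite extension of the modules $\F_p\otimes I^{\otimes j}\otimes Y$, which are bounded below. It is also a retract of a finite extension of the modules $\Hom(\F_p\otimes I^{\otimes j},Y)$, which are bounded above.

So there is an $\fm$-torsion $R_1$-module $U_0$ with $U_0\otimes_RB_w\neq0$, which is bounded below if $d<0$ and bounded above if $d>0$. Then $\mathcal{M}\otimes_{R'}U_0[s]$ is bounded on the same side. But $s$ acts invertibly on it, so it is zero. This contradicts (iv).
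\end{proof}

\section{Fields}\label{sec:fields}

In this section $X$ has height $n<\infty$. A \emph{field point} is a pair $(T,K)$, where $T$ is an $\E_\infty$-$R$-algebra and $K$ is a $T$-algebra lying over $\fm$. We require that $\pi_*K$ is an even graded field and that $\pi_*T\to\pi_*K$ is onto. Write $K_*Z=\pi_*(Z\otimes_RK)$. By the K\"unneth formula, the closed set of the $R$-algebra $K$ is a single point of $X$.

\begin{lem}\label{lem:enough}
Every $x\in X$ comes from a field point.
\end{lem}

\begin{proof}
Let $n\geq1$. By \cite[Theorem 5.1]{BSY}, there is a perfect $\F_p$-algebra $A$ of Krull dimension zero and an $\E_\infty$-map from $L_{T(n)}R$ to the Lubin--Tate theory $E(A)$ which detects nilpotence. In particular, an algebra which is $T(n)$-locally nonzero remains so after base change to $E(A)$. The quotient $E(A)/(p,u_1,\dots,u_{n-1})$ is an $E(A)$-algebra \cite{HW}, with homotopy $A[u^{\pm1}]$. Its tensor product with $B_x$ over $R$ is therefore nonzero, and stays nonzero after localizing at some prime of $A$. The localizations of $E(A)$ and of this quotient form the required pair.

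Let $n=0$. We argue as in \cite{Mat17}. Given a rational $\E_\infty$-ring $T$ with a point $t$, and $c\in\pi_*T$, invert $c$ if it does not vanish at $t$. Otherwise kill $c$ with an $\E_\infty$-cell. In each case $t$ lifts, by Lemma \ref{lem:points}(b). Indeed, for even $c$ the new ring is $T/c$ as a module, and for odd $c$ the free algebra on $c$ is an extension of two shifts of $\Q$. Iterating from $(R,x)$, and using Lemma \ref{lem:points}(d), we reach a ring $T=K$ whose homotopy is a field.
\end{proof}

By the \emph{rank} of $Z$ at $K$ we mean the pair consisting of the even and odd dimensions of $K_*Z$. For a finite cell module $Z$, the dimensions of all the $K_*P(Z)$ depend only on this rank. To see this, note that attaching a cell gives a cofiber sequence which is short exact on $K_*$ and has a sphere at one end. By $(*)$, the dimensions for the middle term and those for the other end determine each other, by a recursion on $k$ which involves only the parity of the sphere. By induction on the cells, the dimensions agree with those for a sum of spheres of the same rank.

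\begin{lem}\label{lem:rank}
A finite cell $R$-module has the same rank at all field points.
\end{lem}

\begin{proof}
We induct on the number of cells. Let the last cell be attached to a cell module $N$ along $y\in\pi_*N$. We must show that $y$ is zero in $K_*N$ for all $K$ or for none. Let $N_i\subseteq N$ consist of the first $i$ cells. Choose $i$ least such that $y$ is zero in $K_*(N/N_i)$ for all $K$. If $i=0$ we are done.

Otherwise put $N'=N/N_{i-1}$, shifted so that its bottom cell $e$ has degree $0$. In each $K_*N'$ we have $y=f\cdot e$ for some $f\in\pi_*T$. By minimality, $y\neq0$ in some $K_*N'$, so $e\neq0$ there. By induction $N'$ and $N/N_i$ have constant rank, so $e\neq0$ in every $K_*N'$. Thus each $N'^{\otimes a}/e^{\otimes a}$ has constant rank. By Lemma \ref{lem:enough} and the preceding paragraph, $(N',e)$ is uniform. Proposition \ref{prop:const} now shows that $y\neq0$ in every $K_*N'$, and hence in every $K_*N$.
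\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg} at finite height]
Let $K$ and $K'$ come from field points. Write $K'$ as a filtered colimit of finite cell modules $N$ under $R$. The class $R\to N$ is nonzero in $K'_*N$. By Lemma \ref{lem:rank}, applied to $N$ and to the cofiber of this class, it is nonzero in $K_*N$. So $K'\otimes_RK\neq0$, and $K$ and $K'$ define the same point. Now apply Lemma \ref{lem:enough}.
\end{proof}

\section{Amalgamation}\label{sec:amalg}

We now prepare for infinite height by sharpening Lemma \ref{lem:points}(c).

A \emph{pointed ring} $(T,t)$ is an $\E_\infty$-$\F_p$-algebra together with a point. Let $k(t)$ be the perfect closure of the graded residue field of $\fp_t$, graded by $\Z[1/p]$. After localizing $T$ and taking $p$-th powers, we may represent elements of $k(t)$ by elements of $\pi_*T$. Let $(T_1,t_1)$ and $(T_2,t_2)$ be pointed rings under $(T,t)$. An \emph{amalgam} is a point $w$ of $T_1\otimes_TT_2$ lying over $t_1$ and $t_2$. It determines a map
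\[
k(t_1)\otimes_{k(t)}k(t_2)\longrightarrow k(w).
\]

Call $c\in k(t_1)$ a \emph{scalar} over $T$ if $c\otimes1=1\otimes c$ at every amalgam of $(T_1,t_1)$ with itself. Call $(T,t)$ \emph{full} if every scalar, in every pointed ring under it, lies in $k(t)$.

\begin{lem}\label{lem:full}
Every pointed ring maps to a full one.
\end{lem}

\begin{proof}
Put $T^0=T$. Let $T^{i+1}$ be the tensor product over $T^i$ of all compact pointed $T^i$-algebras, with a point lying over each of their points. Let $T^\infty$ be the colimit. Suppose that $c\in k(t_1)$ is a scalar over $T^\infty$. The amalgams at which $c\otimes1\neq1\otimes c$ form a closed set. So Lemma \ref{lem:points}(d) shows first that $c$ is a scalar over some $T^i$. It then shows that $c$ comes from a scalar $c'$ on a compact pointed $T^i$-algebra $T'$ mapping to $T_1$. There is a second pointed map $T'\to T^{i+1}\to T_1$. The two maps define an amalgam, so they agree on $c'$. Hence $c$ comes from $T^{i+1}$.
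\end{proof}

For the rest of this section $(T,t)$ is full, and we write $K=k(t)$ and $k_i=k(t_i)$. Since $K$ is perfect, tensor products of the $k_i$ over $K$ are reduced.

\begin{lem}\label{lem:dense}
An element of $k_1\otimes_Kk_2$ which vanishes at every amalgam is zero. The same holds for any finite number of factors.
\end{lem}

\begin{proof}
Fix $(T_2,t_2)$, and choose a counterexample $\sum_{i=1}^ma_i\otimes b_i$ with $m$ least over all $(T_1,t_1)$. The $b_i$ are linearly independent over $K$, and we may assume that $a_1=1$. Let $w$ be an amalgam of $T_1$ with itself. Then $\sum(a_i\otimes1-1\otimes a_i)\otimes b_i\in k(w)\otimes_Kk_2$ is shorter, and it vanishes at every amalgam of $w$ and $t_2$. So it is zero. Thus the $a_i$ are scalars, and they lie in $K$. Our element is therefore $1\otimes b$ with $b\neq0$, which vanishes at no amalgam. This is a contradiction, since amalgams exist. The case of more factors follows by induction.
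\end{proof}

\begin{lem}\label{lem:one}
Let $a\in k_1$ and $b\in k_2$ have the same degree, and let $g\in k_1\otimes_Kk_2$. Suppose that some prime of $k_1\otimes_Kk_2$ contains $a-b$ but not $g$. Then there is an amalgam at which $a=b$ and $g\neq0$.
\end{lem}

\begin{proof}
Suppose first that $a$ is algebraic over $K$, with minimal polynomial $\mu$. Then $\mu$ is separable and $\mu(b)=0$. Write $0=\mu(a)-\mu(b)=(a-b)\nu(a,b)$. The element $\nu(a,b)g$ is nonzero at the given prime, so it is nonzero at some amalgam by Lemma \ref{lem:dense}. That amalgam is the one we want.

Now let $a$ be transcendental, and suppose that there is no such amalgam. Then $g$ is nilpotent on the cofiber of $a-b$ on $B_{t_1}\otimes_TB_{t_2}$. After replacing $g$ by a power, we have
\[
g=(a-b)u\qquad\text{for some }u\in\pi_*(B_{t_1}\otimes_TB_{t_2}).
\]
The class $u$ lifts to $N\otimes_TB_{t_2}$ for a perfect $T$-module $N$ mapping to $B_{t_1}$. Choose $\varepsilon=\sum\varepsilon_\sigma\sigma$ annihilating $N^{\otimes k}$, as in Lemma \ref{lem:smith}. Apply it to $u^{\otimes k}$ and map to $B_{t_1}^{\otimes k}\otimes B_{t_2}^{\otimes k}$. This gives $\sum_\sigma\varepsilon_\sigma\prod_iu_{\sigma(i),i}=0$, where subscripts indicate tensor factors. There are no signs, because $|u|$ is even or $p=2$. Multiplying by $\prod_{i,j}(a_j-b_i)$, we get
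\[
\sum_\sigma\varepsilon_\sigma\prod_i\Big(g_{\sigma(i),i}\prod_{j\neq\sigma(i)}(a_j-b_i)\Big)=0.
\]
By Lemma \ref{lem:dense}, this identity holds in $k_1^{\otimes k}\otimes_Kk_2^{\otimes k}$.

Choose $\sigma$ with $\varepsilon_\sigma\not\equiv0\pmod p$, and let $k'$ be the residue field of the given prime. Map to $k'^{\otimes k}$ by pairing the $\sigma(i)$-th copy of $k_1$ with the $i$-th copy of $k_2$. All terms except that of $\sigma$ go to zero. The term of $\sigma$ goes to a unit times $\prod_{i\neq j}(a_j-a_i)$. This is nonzero because $a$ is transcendental, a contradiction.
\end{proof}

\begin{prop}\label{prop:amalg}
Let $(T,t)$ be full. Let $(a_i)$ in $k_1$ and $(b_i)$ in $k_2$ be families, with $|a_i|=|b_i|$, which satisfy the same polynomial relations over $K$. Then there is an amalgam at which $a_i=b_i$ for all $i$.
\end{prop}

\begin{proof}
By compactness we may assume that the families are finite, and we induct on their size. Let $T[s]=T\otimes_{\F_p}\F_p[s]$ with $|s|=|a_1|$. Replace $T_1$ and $T_2$ by $T_1[s]$ and $T_2[s]$, with points over $t_1$ and $t_2$ at which $s=a_1$ and $s=b_1$ respectively.

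For any two $T[s]$-algebras, the tensor product over $T[s]$ is the cofiber of $s\otimes1-1\otimes s$ on the tensor product over $T$. So an amalgam over $T$ at which $s\otimes1=1\otimes s$ lifts to the tensor product over $T[s]$. By Lemma \ref{lem:one} with $g=1$, the points $t_1$ and $t_2$ therefore lie over the same point $t'$ of $T[s]$. Its field $k(t')$ is the perfect closure of $K(a_1)$.

It remains to show that $(T[s],t')$ is full, since we can then apply the inductive hypothesis over $T[s]$. Let $(T_3,t_3)$ be a pointed ring under it, and let $c\in k(t_3)$ lie outside $k(t')$. Then $g=c\otimes1-1\otimes c$ is nonzero in the reduced ring $k(t_3)\otimes_{k(t')}k(t_3)$. So some prime of $k(t_3)\otimes_Kk(t_3)$ contains $s\otimes1-1\otimes s$ but not $g$. Lemma \ref{lem:one} now gives an amalgam over $T[s]$ at which $g\neq0$. Thus $c$ is not a scalar.
\end{proof}

\section{Augmentation}

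Let $F$ be the free $\E_\infty$-$\F_p$-algebra on one class, of any degree, graded by weight.

\begin{prop}\label{prop:aug}
Suppose that every element of positive weight in $\pi_*F$ vanishes at $x\in|F|$. Then $x$ is in the image of the map $|\F_p|\to|F|$ given by the augmentation. That is, $B_x\otimes_F\F_p\neq0$.
\end{prop}

We recall the structure of $\pi_*F$ from \cite{CLM} and \cite[Chapter IX]{BMMS}. It is a polynomial algebra if $p=2$, and a free graded commutative algebra if $p$ is odd, on the admissible Dyer--Lashof monomials satisfying the excess condition. In particular it is coherent.

Let $\xi$ be one of these generators, of odd degree if $p$ is odd. Let $F_\xi$ be the free $\E_2$-$\F_p$-algebra on $\xi$, with its map to $F$. Then
\[
\pi_*F_\xi=\F_2[Q_1^i\xi: i\geq0]\quad\text{or}\quad\pi_*F_\xi=\Lambda(Q_1^i\xi: i\geq0)\otimes\F_p[\beta Q_1^i\xi: i\geq1].
\]
Here $Q_1$ is the lowest operation other than the $p$-th power. The classes $Q_1\xi$ and $\beta Q_1\xi$ are again generators of $\pi_*F$. Indeed, for $p$ odd let $\xi=\beta^\epsilon Q^s\xi'$ have degree $2m-1$. The excess condition $2s>|\xi'|$ and the parity of $|\xi|$ give $m\leq ps-\epsilon$, so that $Q^m\xi$ is admissible. For $p=2$ the claim is immediate in lower indexing.

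So the generators fall into chains. Let $\Xi$ be the set of those $\xi$ which are not $Q_1$ of another generator. Then $\pi_*F$ is the tensor product of the rings $\pi_*F_\xi$ for $\xi\in\Xi$ and a polynomial ring on a set $\Gamma$ of even generators. The set $\Gamma$ is empty if $p=2$.

The next argument is modelled on the use of the complexes $G_k$ by Devinatz, Hopkins and Smith \cite{DHS}.

\begin{lem}\label{lem:e2}
In the situation of Proposition \ref{prop:aug}, $B_x\otimes_{F_\xi}\F_p\neq0$.
\end{lem}

\begin{proof}
Give $\xi$ weight one, and say that something holds ``on $B_x$'' if it holds after applying $B_x\otimes_{F_\xi}-$. The bar construction $\F_p\otimes_{F_\xi}\F_p$ is a tensor algebra on one primitive class $e$. So the $F_\xi$-module $\F_p$ has one cell $e^w$ in each weight $w\geq0$. Let $D_w$ consist of the cells of weight at most $w$.

For $q=p^i$ put $G_i=D_{q-1}$ and $G_i'=D_{(p-1)q-1}$. The functional dual to $e^q$ defines a self-map $\delta$ of the module $\F_p$, which acts on cells by $e^a\mapsto\binom{a}{q}e^{a-q}$. The maps $\delta$ and $\delta^{p-1}$ give cofiber sequences
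\[
G_i\to G_{i+1}\to G_i'(q),\qquad G_i'\to G_{i+1}\to G_i((p-1)q).
\]
Here parentheses indicate a shift in weight and degree. Composing the two boundary maps gives a self-map $b$ of $G_i$, of weight $pq$.

This map is nilpotent on $B_x$. Indeed, $\pi_*\End_F(F\otimes_{F_\xi}G_i)$ is finitely generated over the coherent ring $\pi_*F$. So a large power of $b$ is a finite sum of endomorphisms multiplied by elements of $\pi_*F$ of positive weight. These elements are central, and they are nilpotent on $B_x$.

Suppose that both inclusions into $G_{i+1}$ are null on $B_x$. Then both boundary maps are split epimorphisms on $B_x$, and so is $b$. Since $b$ is nilpotent, $G_i$ vanishes on $B_x$.

Now suppose that the algebra $\F_p$ vanishes on $B_x$. Then the unit map to some $D_{w_0}$ is null on $B_x$. For weight reasons, the multiplication restricts to maps $D_w\otimes D_{w_0}\to D_{w+w_0}$. So every inclusion $D_w\to D_{w+w_0}$ is null on $B_x$. By the previous paragraph, $G_i$ vanishes on $B_x$ once $p^i\geq w_0$. By the same paragraph, so do $G_{i-1},\dots,G_0=F_\xi$. This says that $B_x=0$, which is false.
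\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aug}]
The description of $\pi_*F$ shows that, as $F$-modules under $F$,
\[
\F_p\simeq\bigotimes_{\xi\in\Xi}(F\otimes_{F_\xi}\F_p)\otimes\bigotimes_{g\in\Gamma}F/g.
\]
Each $F\otimes_{F_\xi}\F_p$ is an $F$-algebra, and its closed set contains $x$ by Lemma \ref{lem:e2}. If $g\in\Gamma$, then $p$ is odd and the symmetric square of $F/g$ is $F/g$. So $F/g$ has a unital product, and $g$ acts on it by zero. Hence the unit of $\End(F/g)$ extends over $F/g$. The closed set of $\End(F/g)$ also contains $x$.

Let $A$ be the tensor product of all these algebras. Then $B_x\otimes_FA\neq0$ by Lemma \ref{lem:points}(a). The unit of $A$ factors through the module $\F_p$, so $B_x\otimes_F\F_p\neq0$.
\end{proof}

\section{Cells}\label{sec:cells}

It remains to prove Theorem \ref{thm:alg} when $X$ has infinite height. Let $\Sph$ be the $p$-local sphere. Write $R$ as a transfinite composite of $\E_\infty$-cell attachments, starting from $\Sph$. We show by induction that $X$ maps to a single point of each stage. The last stage is $R$, so this will finish the proof.

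For $x,x'\in X$, both $B_x$ and $B_{x'}$ have nonzero mod $p$ homology. So $B_x\otimes_\Sph B_{x'}\neq0$, which starts the induction. Limit stages are covered by Lemma \ref{lem:points}(d). So consider $S\to S'\to R$, where $S'$ is obtained from $S$ by attaching an $m$-cell and $X$ maps to a single point of $S$.

Let $\tilde F$ be the free $\E_\infty$-$\Sph$-algebra on a class of degree $m$. The attaching map has two nullhomotopies in $S'\otimes_SS'$. Their difference $z$ identifies $S'\otimes_SS'$ with $S'\otimes\tilde F$, and the multiplication with the augmentation. Hence
\begin{equation}\label{eq:diag}
R\otimes_{S'}R\simeq(R\otimes_SR)\otimes_{\tilde F}\Sph.
\end{equation}
In a threefold tensor product over $S$ we have $z_{02}=z_{01}+z_{12}$.

Put $H=H_*(\tilde F;\F_p)=\pi_*F$. This is a Hopf algebra, whose coproduct and antipode come from addition and negation of the generator. Each weight of $H$ is bounded below and of finite type. Choose a homogeneous basis, and well-order it first by weight and then by degree. For a basis element $h$, the coproduct of $h$ is $h\otimes1$ plus terms whose first factor precedes $h$. Likewise, the Steenrod coaction on $h$ is $1\otimes h$ plus terms whose factor in $H$ precedes $h$.

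A \emph{reference} is a pointed ring $(T,t)$ together with an $\E_\infty$-map $R\to T$ such that $t$ lies over $X$. By Lemma \ref{lem:height}, there is a reference over each point of $X$. For $x\in X$, let $W_x$ be the closed set of points of $R\otimes_ST$ which lie over $x$ and $t$. It is nonempty, by the inductive hypothesis and Lemma \ref{lem:points}(c). The class $z$ and the $\F_p$-algebra structure of $T$ give a map $k(t)\otimes H\to k(w)$ for each $w\in W_x$. Let
\[
I_x(T)\subseteq k(t)\otimes H
\]
be the ideal of elements which vanish on all of $W_x$.

\begin{lem}\label{lem:ideal}
For every reference $T$, the ideal $I_x(T)$ does not depend on $x\in X$.
\end{lem}

\begin{proof}
Suppose not. Among all $T$, $x$, $x'$ and all $f\in I_x(T)\smallsetminus I_{x'}(T)$, choose one for which the leading basis element $h$ of $f$ is least. Normalize its coefficient to be $1$. Put $C=R\otimes_ST$ and $W=\bigcup_{x''\in X}W_{x''}$.

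We claim that the two pullbacks $f_1$ and $f_2$ of $f$ agree at every point of
\[
C\otimes_RC=R\otimes_ST\otimes_ST
\]
which lies over $W$ in both factors. Let $t'$ be the image of such a point in $T'=T\otimes_ST$. Make $(T',t')$ a reference by means of the first factor. Then $f_1$ is the image of $f$ in $k(t')\otimes H$.

The element $f_2$ is formed from $z_{02}=z_{01}+z_{12}$ and the second $\F_p$-algebra structure. Use the coproduct to expand it in terms of $z_{01}$, and then the coaction to pass to the first $\F_p$-algebra structure. The coefficients that appear come from $\pi_*T'$. So $f_2$ is also given by an element of $k(t')\otimes H$, with leading term $h$ and leading coefficient $1$.

Both elements lie in $I_x(T')$, and their difference has a smaller leading term. By minimality, the difference lies in $I_{x''}(T')$ for every $x''\in X$. This proves the claim.

After localizing $T$, a power of $f$ is represented by some $\varphi\in\pi_*C$. Put
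\[
A_0=R\otimes_SB_t,\qquad A=A_0\otimes_R\End(Y).
\]
These are $C$-algebras, and $V(A)=W$ maps onto $X$. By the claim, $\varphi\otimes1-1\otimes\varphi$ is nilpotent in $\pi_*(A_0\otimes_RA)$. This is a ring of characteristic $p$. So, after replacing $\varphi$ by $\varphi^{p^j}$ for large $j$, we have $\varphi\otimes1=1\otimes\varphi$ there.

Write $B_t$ as a filtered colimit of perfect $S$-modules $N_0$, and put $N=R\otimes_SN_0$. For $N_0$ far enough along, the unit lifts to some $e\in\pi_0N_0$, the class $\varphi$ lifts to some $y\in\pi_*N$, and
\[
y=\varphi\cdot e\quad\text{in }\pi_*(N\otimes_RA).
\]
The composite $N\otimes_RA\to A_0\otimes_RA\to A$ is a retraction of $e$. The pair $(N,e)$ is uniform, because it is defined over $S$ and $X$ maps to a single point of $S$.

So Proposition \ref{prop:const} applies to the triple $(C,A,\varphi)$. Since $\varphi$ vanishes on $W_x$, it vanishes on all of $W$. This contradicts $f\notin I_{x'}(T)$.
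\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg} at infinite height]
Let $x,x'\in X$. We must show that they have the same image in $|S'|$. By Lemma \ref{lem:full} we may choose a full reference $(T,t)$. Put $C=R\otimes_ST$, and let $\mathfrak{q}$ be a minimal prime over $I_x(T)=I_{x'}(T)$.

A finite product of elements outside $\mathfrak{q}$ does not vanish on all of $W_x$. By compactness, there is a point $w\in W_x$ at which no element outside $\mathfrak{q}$ vanishes. By minimality, the kernel of $k(t)\otimes H\to k(w)$ is exactly $\mathfrak{q}$. In the same way we find $w'\in W_{x'}$ with kernel $\mathfrak{q}$.

Proposition \ref{prop:amalg} now gives a point $v$ of $C\otimes_TC$, lying over $w$ and $w'$, at which the two maps from $H$ to $k(v)$ agree. Number the factors of $C\otimes_TC=R\otimes_SR\otimes_ST$ as $0,1,2$. Those two maps are defined by $z_{02}$ and $z_{12}$, and $z_{01}=z_{02}-z_{12}$. So the map $H\to k(v)$ defined by $z_{01}$ is the convolution of a ring homomorphism with its own inverse. It is therefore the augmentation.

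Thus the image of $v$ in $|F|$ under $z_{01}$ satisfies the hypothesis of Proposition \ref{prop:aug}. By that proposition and Lemma \ref{lem:points}(c), $v$ lifts to a point of
\[
(C\otimes_TC)\otimes_F\F_p\simeq(C\otimes_TC)\otimes_{\tilde F}\Sph.
\]
By \eqref{eq:diag}, this gives a point of $R\otimes_{S'}R$ lying over $x$ and $x'$. Hence $x$ and $x'$ have the same image in $|S'|$, and the induction is complete.
\end{proof}

\begin{thebibliography}{BCHNP}

\bibitem[Ang]{Ang} V. Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. \textbf{12} (2008).

\bibitem[Bal10]{Bal10} P. Balmer, \emph{Spectra, spectra, spectra -- tensor triangular spectra versus Zariski spectra of endomorphism rings}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem[Bal20]{Bal20} P. Balmer, \emph{Nilpotence theorems via homological residue fields}, Tunis. J. Math. \textbf{2} (2020).

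\bibitem[BCHNP]{BCHNP} T. Barthel, N. Castellana, D. Heard, N. Naumann and L. Pol, \emph{Quillen stratification in equivariant homotopy theory}, Invent. Math. \textbf{239} (2025).

\bibitem[BCHV]{BCHV} T. Barthel, N. Castellana, D. Heard and G. Valenzuela, \emph{On stratification for spaces with Noetherian mod $p$ cohomology}, Amer. J. Math. \textbf{144} (2022).

\bibitem[BCR]{BCR} D. Benson, J. Carlson and J. Rickard, \emph{Thick subcategories of the stable module category}, Fund. Math. \textbf{153} (1997).

\bibitem[BG]{BG} D. Benson and J. Greenlees, \emph{Stratifying the derived category of cochains on $BG$ for $G$ a compact Lie group}, J. Pure Appl. Algebra \textbf{218} (2014).

\bibitem[BHR]{BHR} T. Barthel, L. Hyslop and M. Ramzi, \emph{Geometric points in tensor triangular geometry}, preprint.

\bibitem[BKS]{BKS} P. Balmer, H. Krause and G. Stevenson, \emph{Tensor-triangular fields: ruminations}, Selecta Math. \textbf{25} (2019).

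\bibitem[BMMS]{BMMS} R. Bruner, J. P. May, J. McClure and M. Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.

\bibitem[BSY]{BSY} R. Burklund, T. Schlank and A. Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.

\bibitem[CLM]{CLM} F. Cohen, T. Lada and J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.

\bibitem[DHS]{DHS} E. Devinatz, M. Hopkins and J. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. \textbf{128} (1988).

\bibitem[DS]{DS} I. Dell'Ambrogio and D. Stanley, \emph{Affine weakly regular tensor triangulated categories}, Pacific J. Math. \textbf{285} (2016).

\bibitem[GM]{GM} J. Greenlees and J. P. May, \emph{Completions in algebra and topology}, in Handbook of Algebraic Topology, North-Holland, 1995.

\bibitem[Hop]{Hop} M. Hopkins, \emph{Global methods in homotopy theory}, in Homotopy Theory (Durham, 1985), London Math. Soc. Lecture Note Ser. 117, 1987.

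\bibitem[HS]{HS} M. Hopkins and J. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. \textbf{148} (1998).

\bibitem[HW]{HW} J. Hahn and D. Wilson, \emph{Quotients of even rings}, arXiv preprint, 2018.

\bibitem[Mat15]{Mat15} A. Mathew, \emph{A thick subcategory theorem for modules over certain ring spectra}, Geom. Topol. \textbf{19} (2015).

\bibitem[Mat17]{Mat17} A. Mathew, \emph{Residue fields for a class of rational $\E_\infty$-rings and applications}, J. Pure Appl. Algebra \textbf{221} (2017).

\bibitem[Nee]{Nee} A. Neeman, \emph{The chromatic tower for $D(R)$}, Topology \textbf{31} (1992).

\bibitem[Rav]{Rav} D. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Stud. 128, Princeton, 1992.

\end{thebibliography}

\end{document}
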